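\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm,fullpage}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Hh}{\mathcal{H}}
\newcommand{\Gr}{\mathfrak{G}}
\newcommand{\Sym}{\mathrm{Sym}}
\newcommand{\Rf}{\mathrm{Ref}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}{Remark}[section]

\title{A group of intermediate growth with Shalom's property $H_{FD}$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We construct a finitely generated group of intermediate growth on which every harmonic cocycle is a homomorphism. In particular, the group has Shalom's properties $H_T$ and $H_{FD}$. Thus the cohomological property behind the Shalom--Ozawa proof of Gromov's theorem does not force a group of subexponential growth to be virtually nilpotent. The group acts on a rooted tree in which levels of Grigorchuk's tree alternate with levels made of long cycles. The former control the growth, through inverted orbits, and the latter control the cohomology.
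\end{abstract}

\section{Introduction}

Affine isometric actions on Hilbert spaces carry a good deal of information about the large scale geometry of amenable groups. Following Shalom \cite{shalom}, a finitely generated group $G$ has {\it property $H_{FD}$} if every unitary representation $\pi$ with nonzero reduced cohomology $\overline{H}^1(G,\pi)$ has a nonzero finite dimensional subrepresentation. It has the stronger {\it property $H_T$} if every such $\pi$ has a nonzero invariant vector. Shalom proved that an infinite amenable group with property $H_{FD}$ has a finite index subgroup which maps onto $\Z$. This is the main step of Gromov's theorem on groups of polynomial growth \cite{gromov}, and Ozawa \cite{ozawa} obtained a new proof of that theorem by deriving $H_{FD}$ directly from polynomial growth.

The property also holds for many groups of exponential growth. Shalom's examples include polycyclic groups and the lamplighter group $\Z_2\wr\Z$. Erschler and Ozawa \cite{eo} gave a criterion in terms of the random walk, and further examples were constructed in \cite{bz,ez}.

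To our knowledge no group of intermediate growth was known to have property $H_{FD}$. Grigorchuk's group \cite{grigorchuk} does not have it, and neither does any amenable group with an infinite torsion quotient. The criterion of \cite{eo} requires the random walk to stay within diffusive distance of the origin with positive probability, and it is open whether the walk on a group of intermediate growth can be diffusive even along a subsequence of times \cite{ez-lacunary}. There is also a structural difficulty. In a group of subexponential growth the kernel of a homomorphism to $\Z$ is finitely generated and cannot be exponentially distorted. So neither the lamplighter mechanism nor the polycyclic one is available, and one might expect that property $H_{FD}$ together with subexponential growth implies virtual nilpotence.

We show that it does not. Let $\alpha=0.7674\ldots$ be the growth exponent of Grigorchuk's group.

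\begin{theorem}\label{th:main}
There exist a finitely generated group $G$ of intermediate growth and a surjective homomorphism $\chi:G\to\Z$ with the following property. For every unitary representation $\pi$ of $G$, every class in $\overline{H}^1(G,\pi)$ is represented by a cocycle $g\mapsto\chi(g)v$, where $v$ is an invariant vector. In particular, $G$ has properties $H_T$ and $H_{FD}$. Moreover, its balls satisfy
\[
\liminf_{r\to\infty}\frac{\log\log|B(r)|}{\log r}\le\alpha .
\]
\end{theorem}

\subsection*{Idea of the construction}

Subexponential growth can be certified by looking at one ball at a time. The same is true of the assertion that harmonic cocycles are small on given elements. We therefore build $G$ in stages, so that at some scales it looks like a group of small growth, and at other scales like a group whose cocycles we can compute. This way of alternating between approximations goes back to Grigorchuk \cite{grigorchuk}.

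For the first kind of scale we use many levels of Grigorchuk's tree, with lamps attached. The growth is then bounded by the size of inverted orbits, as in the work of Bartholdi and Erschler \cite{be}. For the second kind we use long cycles, or bubbles, rotated simultaneously by a generator $t$. Such Schreier graphs appear in \cite{kv,ak}, and we use the confinement argument of \cite{kv}: a word which rotates the cycles by a small amount cannot carry a particle between two distant marked points.

If $t$ moved the marked points, its conjugates would produce a lamplighter subgroup and exponential growth. We avoid this by arranging the cycles in rows. The generator $t$ rotates one row, the marked points lie on another, and an involution $e$ exchanges the rotating row with a third one. Then $t$ commutes with $ete$. At a deep level $t$ rotates a third of all the cycles, while the commutator $u=[t,e]$ rotates only two of them. By orthogonality, a harmonic cocycle must be much smaller on $u$ than on $t$. In the limit it vanishes on $u$ and on all generators other than $t^{\pm1}$.

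\subsection*{Structure of the paper and notation}

Section \ref{s:prelim} recalls wreath products, Grigorchuk's group and harmonic cocycles. The group is defined in Section \ref{s:group} and its growth is estimated in Section \ref{s:growth}. Section \ref{s:lamps} contains a vanishing criterion for reduced cohomology. In Section \ref{s:cocycles} we compute the cocycles in the limit of long bubbles and prove Theorem \ref{th:main}.

Groups act on sets from the right. We write $g^h=h^{-1}gh$ and $[g,h]=g^{-1}g^h$.

\section{Preliminaries}\label{s:prelim}

For a group $H$ and a set $X$, let $H\wr\Sym(X)$ denote the unrestricted wreath product $H^X\rtimes\Sym(X)$. An element $g$ consists of a permutation $x\mapsto x.g$ and {\it sections} $g_x\in H$, and $(gh)_x=g_xh_{x.g}$. Thus the section of a word at $x$ is the product of the sections met by a particle which starts at $x$ and moves according to the word.

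Grigorchuk's group $\Gr$ acts on binary sequences. It is generated by the involution $a$, which changes the first letter, and by $b=(a,c)$, $c=(a,d)$, $d=(1,b)$. The set $V=\{1,b,c,d\}$ is a Klein four-group. The {\it inverted orbit} of a word $s_1\cdots s_r$ on level $n$ is the set of $x\in\{0,1\}^n$ such that $x.s_1\cdots s_i=1^n$ for some $0\le i\le r$. We use the following facts, for which see \cite{bartholdi}, \cite{be} and \cite{bg} respectively.

\begin{theorem}\label{th:grig}
There is a constant $K$ such that for all $r,n\ge1$:
\begin{enumerate}
\item[(i)] $\Gr$ has at most $\exp(Kr^\alpha)$ elements of length at most $r$;
\item[(ii)] the inverted orbit on level $n$ of a word of length at most $r$ has at most $Kr^\alpha$ points;
\item[(iii)] up to loops and multiple edges, the Schreier graph of $\Gr$ on $\{0,1\}^n$ is a path with endpoints $1^n$ and $1^{n-1}0$.
\end{enumerate}
\end{theorem}

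We regard unitary representations as orthogonal representations on real Hilbert spaces. A {\it cocycle} for $(\pi,\Hh)$ is a map $\beta$ with $\beta(gh)=\beta(g)+\pi(g)\beta(h)$. It defines an affine action $g\cdot x=\pi(g)x+\beta(g)$. The cocycle is an {\it almost coboundary} if it is a pointwise limit of coboundaries $g\mapsto\pi(g)x-x$, that is, if there are points $y_n$ with $\|g\cdot y_n-y_n\|\to0$ for every $g$. The reduced cohomology is the space of cocycles modulo almost coboundaries. If the restriction of $\beta$ to a finite index subgroup is an almost coboundary, then so is $\beta$, as one sees by averaging the points $y_n$ over coset representatives.

Fix a finite symmetric list $S$ of generators. The {\it energy} of $\beta$ is $\mathcal{E}(\beta)=\sum_{s\in S}\|\beta(s)\|^2$, and $\beta$ is {\it harmonic} if $\sum_{s\in S}\beta(s)=0$. For the inner product defined by $\mathcal{E}$, the harmonic cocycles form the orthogonal complement of the coboundaries. Hence every reduced class has a unique harmonic representative. The projection of a harmonic cocycle to a subrepresentation is again harmonic.

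\section{The sheared bubble group}\label{s:group}

Let $F$ be the group generated by involutions $a,e$, the Klein four-group $V=\{1,b,c,d\}$ and an element $t$, subject to the relations
\begin{equation}\label{eq:rel}
[a,t]=1,\qquad [v,t]=[v,e]=1\quad(v\in V),\qquad [t,t^e]=1 .
\end{equation}
We use the generators $S=\{a,b,c,d,e,t,t^{-1}\}$ for $F$ and for all its quotients. Let $\chi:F\to\Z$ be the exponent sum of $t$, and put
\[
u=[t,e],\qquad t_1=t^e,\qquad t_0=t^{ea}.
\]
Let $N$ be the normal closure of $[e,a]$ in $F$. Since $t^a=t$, we have
\begin{equation}\label{eq:modN}
t_0\equiv t^{ae}=t_1 \pmod N .
\end{equation}

A {\it recursion} is a homomorphism $\psi:F\to F\wr\Sym(X)$, where $X$ is a finite set with a marked point $o$. We call it {\it admissible} if the following hold.
\begin{enumerate}
\item[(A1)] All sections of $t$ equal $t$. The element $e$ fixes $o$, has section $e$ there, and has no other nontrivial section. The sections of $a,b,c,d$ lie in $\{a\}\cup V$.
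\item[(A2)] $F$ acts transitively on $X$, and every element of $F$ is the section at $o$ of an element fixing $o$.
\item[(A3)] $\psi(N)$ contains $N^X$.
\end{enumerate}
Given (A2), property (A3) follows by conjugation as soon as $\psi(N)$ contains an element with trivial permutation whose only nontrivial section is $[e,a]$.

The composite $\psi\psi'$ of two recursions is obtained by applying $\psi$ and then applying $\psi'$ to each section. It is a recursion on $X\times X'$ with marked point $(o,o')$. Each of (A1)--(A3) passes to composites of admissible recursions.

We need two basic recursions. The {\it Grigorchuk recursion} $\gamma$ has $X=\{0,1\}$ and $o=1$. The element $a$ swaps the two points and has trivial sections. The other generators have trivial permutation and
\[
b=(a,c),\quad c=(a,d),\quad d=(1,b),\quad e=(1,e),\quad t=(t,t).
\]

For $m\ge1$, the {\it bubble recursion} $\theta_m$ has $X=\{0,1,2\}\times\Z/2m\Z$ and $o=(0,0)$. We think of $X$ as three cycles, called {\it rows}. Fix a homomorphism $\omega:V\to\langle a\rangle$ with $\omega(b)=a$. The generators act as follows, with unlisted sections trivial.
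\begin{itemize}
\item $a$ exchanges $(0,z)$ and $(1,z)$ for all $z$.
\item $e$ exchanges $(1,z)$ and $(2,z)$ for all $z$, and has section $e$ at $(0,0)$.
\item $v\in V$ fixes every point, and has sections $v$ at $(0,0)$ and $\omega(v)$ at $(0,m)$.
\item $t$ sends $(2,z)$ to $(2,z+1)$, fixes rows $0$ and $1$, and has section $t$ everywhere.
\end{itemize}
Note that $t_i$, for $i=0,1$, rotates row $i$ by one step and fixes the other rows. All its sections are $t$, except for one section $t^e$, located at $(1-i,0)$.

\begin{lemma}\label{lm:admissible}
These rules define admissible recursions $\gamma$ and $\theta_m$.
\end{lemma}

\begin{proof}
For $\gamma$ the relations of $F$ can be checked in each coordinate, and (A1) is clear. The elements $b,c,d,e,t,b^a$ fix $o$ and have sections $c,d,b,e,t,a$ there, which gives (A2). Finally $[e,a]=(e,e)$, so $[[e,a],b]=([e,a],1)$, which gives (A3).

For $\theta_m$, the elements of $V$ are supported on row $0$. This row is fixed by $e$ and $t$, and the sections involved commute by \eqref{eq:rel}. The elements $a$ and $t$ move disjoint sets of rows and have constant sections. The elements $t$ and $t_1$ rotate different rows, and their sections differ only at their common fixed point $o$, where they are $t$ and $t^e$. So all relations hold, and (A1) is clear.

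Transitivity is also clear. Put $b'=b^{t_0^m}$. This element has trivial permutation, and its nontrivial sections are $a$ at $(0,0)$ and $b$ at $(0,m)$. Together with $V$, $e$ and $t$ it gives (A2). The commutator $[e,b']$ has trivial permutation, and its only nontrivial section is $[e,a]$ at $o$. By \eqref{eq:rel}, $t_1$ commutes with $b$. So \eqref{eq:modN} gives $b'\equiv b$ and $[e,b']\equiv[e,b]=1$ modulo $N$. This proves (A3).
\end{proof}

Now fix two sequences $(n_j)$ and $(m_j)$ of positive integers, and put
\[
\Phi_j=\gamma^{n_1}\theta_{m_1}\cdots\gamma^{n_{j-1}}\theta_{m_{j-1}}\gamma^{n_j}.
\]
Let $X_j$ be the set on which $\Phi_j$ is defined. The infinite composite defines an action of $F$ on a rooted tree which has the sets $X_j$ among its levels. We define $G$ to be the image of $F$ in the automorphism group of this tree. An element killed by $\Phi_j$ or by $\Phi_j\theta_{m_j}$ acts trivially on the tree, so
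\begin{equation}\label{eq:quotient}
G\text{ is a quotient of }\Phi_j(F)\text{ and of }(\Phi_j\theta_{m_j})(F)\text{ for every }j .
\end{equation}

\begin{lemma}\label{lm:not-nilpotent}
For any choice of the sequences, $G$ is not virtually nilpotent.
\end{lemma}

\begin{proof}
Choose vertices $x_j\in X_j$ such that none is an ancestor of another. By (A3), some $g_j\in G$ acts trivially outside the subtree of $x_j$ and acts on this subtree as $[e,a]$. It is nontrivial, since $[e,a]$ permutes the rows of $\theta_{m_j}$ cyclically. The $g_j$ have disjoint supports, so they generate a subgroup which is not finitely generated. A finitely generated virtually nilpotent group has no such subgroup.
\end{proof}

\section{Bounds on the growth}\label{s:growth}

\begin{proposition}\label{pr:growth}
There is a constant $K'$ with the following property. If $\psi$ is an admissible recursion on $X$ and $1\le r\le2^n-2$, then the ball of radius $r$ in $(\psi\gamma^n)(F)$ has at most
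\[
|X|!\,\exp\big(K'|X|\,r^\alpha\log(r+2)\big)
\]
elements.
\end{proposition}

\begin{proof}
By (A1), the sections under $\psi$ of a word of length at most $r$ have length at most $r$. So it suffices to bound the ball of radius $r$ in $\gamma^n(F)$ by $\exp(K'r^\alpha\log(r+2))$.

Let $w$ be a word of length at most $r$, and let $\bar w$ be obtained from it by deleting the letters $e$ and $t^{\pm1}$. The two words induce the same permutation of $\{0,1\}^n$. A particle collects letters from $V\cup\{e\}$ only at $1^n$, and letters $a$ only at $1^{n-1}0$. By Theorem \ref{th:grig}(iii) it cannot visit both points. Hence, by \eqref{eq:rel}, each section factors as
\[
w_x=\bar w_x\,w'_x,\qquad \bar w_x\in\{a\}\cup V,\quad w'_x\in\langle e,t\rangle .
\]
Moreover, $w'_x=t^{\chi(w)}$ unless $x$ belongs to the inverted orbit of $\bar w$.

The set $\{a\}\cup V$ embeds in $\Gr$. So the permutation and all the $\bar w_x$ are determined by the image of $\bar w$ in $\Gr$, for which there are at most $\exp(Kr^\alpha)$ choices. There are $2r+1$ choices for $\chi(w)$. The inverted orbit consists of at most $Kr^\alpha$ of the $r+1$ points nearest to the endpoint $1^n$, so there are at most $(r+2)^{Kr^\alpha}$ choices for it. Finally, $\langle e,t\rangle$ is a quotient of $\Z\wr\Z_2$, so each $w'_x$ takes at most $2(2r+1)^2$ values. Multiplying these bounds proves the claim.
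\end{proof}

\section{Reduced cohomology and lamps on a line}\label{s:lamps}

The next criterion is a variant of Shalom's theorem on the lamplighter group \cite{shalom}. We give a full proof, since we need it for lamps of infinite order and for subquotients of wreath products.

\begin{proposition}\label{pr:lamps}
Let $H$ be a finitely generated group, $M$ an abelian normal subgroup, and $\phi:H\to\Z$ a nontrivial homomorphism. Suppose that every element of $M$ has a finite orbit under conjugation by $\ker\phi$. If $(\pi,\Hh)$ has no nonzero $M$-invariant vector, then every cocycle for $\pi$ is an almost coboundary.
\end{proposition}

\begin{proof}
Let $\beta$ be a cocycle. After rescaling $\phi$, choose $g$ with $\phi(g)=1$. Take $\varepsilon>0$ and a finite symmetric set $\Sigma\subset M$ invariant under conjugation by $\ker\phi$. Put
\[
\Sigma_n=g^n\Sigma g^{-n},\qquad \Delta_n=\sum_{\lambda\in\Sigma_n}(1-\pi(\lambda)),\qquad Q_n=\mathbf{1}_{[\varepsilon,\infty)}(\Delta_n).
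\]
The $\Delta_n$ are positive operators which commute with each other and with $\pi(M)$. For $I\subset\Z$ let $Q_I=\bigvee_{n\in I}Q_n$. Since $h\Sigma_nh^{-1}=\Sigma_{n+\phi(h)}$, we have
\[
\pi(h)Q_I\pi(h)^{-1}=Q_{I+\phi(h)} .
\]
In particular $Q_\Z$ commutes with $\pi(H)$. As $\Sigma$ exhausts $M$ and $\varepsilon\to0$, the projections $Q_\Z$ increase to $1$, because there are no $M$-invariant vectors. So it suffices to treat $Q_\Z\beta$, and we may assume that $Q_\Z=1$.

Let $I$ be finite. The group $M$ acts affinely on $Q_I\Hh$ through the cocycle $Q_I\beta$. The operator $\sum_{n\in I}\Delta_n$ is invertible on this space, so the equation $\sum_{n\in I}\sum_{\lambda\in\Sigma_n}(x-\lambda\cdot x)=0$ has a unique solution $x_I\in Q_I\Hh$. The abelian group $M$ preserves the set of solutions, so $x_I$ is its unique fixed point. Uniqueness, together with the normality of $M$, gives
\begin{equation}\label{eq:fixed}
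Q_Ix_J=x_I\quad(I\subset J),\qquad \pi(h)x_I=x_{I+\phi(h)}-Q_{I+\phi(h)}\beta(h).
\end{equation}

We first show that these points move away from the origin sublinearly. For $n\ge1$ let $d_n=\|x_{[0,n]}-x_{[0,n-1]}\|$. By \eqref{eq:fixed},
\begin{align*}
x_{[0,n+1]}-x_{[0,n]}&=(1-Q_0)\big(x_{[1,n+1]}-x_{[1,n]}\big),\\
x_{[1,n+1]}-x_{[1,n]}&=\pi(g)\big(x_{[0,n]}-x_{[0,n-1]}\big)+\big(Q_{[1,n+1]}-Q_{[1,n]}\big)\beta(g).
\end{align*}
Hence $d_{n+1}\le d_n+\|(Q_{[1,n+1]}-Q_{[1,n]})\beta(g)\|$. The last terms are square summable, as the projections are mutually orthogonal. Therefore $d_n=o(\sqrt n)$. The increments of $x_{[0,n]}$ are also orthogonal, so $\|x_{[0,n]}\|=o(n)$. The same argument applies to $[-n,0]$. With $I_r=[-r,r]$, the inequality $Q_{I_r}\le Q_{[0,r]}+Q_{[-r,0]}$ now gives
\begin{equation}\label{eq:sublinear}
\|x_{I_r}\|=o(r).
\end{equation}

Put $y_R=\frac1R\sum_{r=R+1}^{2R}x_{I_r}$. Fix $h\in H$ and let $k=\phi(h)$. By \eqref{eq:fixed},
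\[
h\cdot y_R-y_R=\frac1R\sum_{r=R+1}^{2R}\big(x_{I_r+k}-x_{I_r}\big)+\frac1R\sum_{r=R+1}^{2R}(1-Q_{I_r+k})\beta(h).
\]
The second average tends to zero because $Q_\Z=1$. The first vanishes if $k=0$. Otherwise, for large $R$, its $r$-th term lies in the range of $Q_{I_{r+|k|}}-Q_{I_{r-|k|}}$ and has norm at most $\|x_{I_{r+|k|}}-x_{I_{r-|k|}}\|$. These ranges are mutually orthogonal when $r$ runs through one residue class modulo $2|k|$. So the first average has norm at most $2|k|\,\|x_{I_{2R+|k|}}\|/R$, which tends to zero by \eqref{eq:sublinear}.
\end{proof}

\section{Upper bound on harmonic cocycles}\label{s:cocycles}

Fix an admissible recursion $\Phi$ on a set $X$ with marked point $o$. We study $(\Phi\theta_m)(F)$ for large $m$ by replacing the cycles with lines.

Let $E=(\Z\wr\Z_2)\times V$ be the group generated by $e,t,V$ subject to those defining relations of $F$ which do not involve $a$. We keep the notation $\chi$ and $u$ in $E$. The subgroup $T=\langle u\rangle$ is infinite cyclic and normal. An element of $E$ is {\it odd} if it is a product containing an odd number of letters $e$. Odd elements invert $T$ and the others centralize it. The quotient $E/T$ is abelian. The kernel of $\chi$ is $E_0=\langle e,u\rangle\times V$, and $E_0/T$ has exponent $2$.

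Let $Y=\{0,1,2\}\times\Z$. Define a homomorphism $\theta_\infty:F\to E\wr\Sym(Y)$ by the rules for $\theta_m$, omitting the marked point $(0,m)$. Let $P$ be the image of $F$ under $\Phi\theta_\infty$. Thus
\[
P\le E\wr\Sym(\Omega),\qquad \Omega=X\times\{0,1,2\}\times\Z ,
\]
and $P$ is transitive on $\Omega$ by (A2).

\begin{lemma}\label{lm:approx}
A word of length less than $m$ which is trivial in $P$ is trivial in $(\Phi\theta_m)(F)$.
\end{lemma}

\begin{proof}
Passing to sections under $\Phi$ does not increase length. So it suffices to show that a word $w$ of length less than $m$ with $\theta_\infty(w)=1$ satisfies $\theta_m(w)=1$.

The permutation under $\theta_m$ is the reduction modulo $2m$ of the one under $\theta_\infty$, so it is trivial. The second coordinate of a particle changes by at most one with each letter, so it avoids at least one of the values $0$ and $m$. If it avoids $m$, the section of $w$ at this particle is the image of a section of $\theta_\infty(w)$ under the natural map $E\to F$. If it avoids $0$, we shift the coordinate by $m$ and use instead the homomorphism $E\to F$ given by $v\mapsto\omega(v)$, $e\mapsto1$, $t\mapsto t$. In both cases the section is trivial.
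\end{proof}

The set $\Omega$ is a union of {\it lines} indexed by $\mathcal{L}=X\times\{0,1,2\}$. An element $g\in P$ permutes the lines, and translates the line $\ell$ by an amount $\tau(g)(\ell)$. The map $\tau:P\to\R^{\mathcal{L}}$ is a cocycle for the representation $(\rho(g)f)(\ell)=f(\ell.g)$. It vanishes on $a$, $e$ and $V$, while $\tau(t)=\xi$ is the indicator function of $X\times\{2\}$. Since $\rho(t)\xi=\xi$, the cocycle $\tau$ is harmonic.

Let $P_1$ be the finite index normal subgroup of $P$ which preserves every line, and let $\Lambda$ be the subgroup acting trivially on $\Omega$. Then $\tau$ embeds $P_1/\Lambda$ in $\Z^{\mathcal{L}}$. The sum of the coordinates of $\tau(g)$ is $|X|\chi(g)$, so $\chi$ is defined on $P$ and vanishes on $\Lambda$. By (A1), all sections of $g\in P$ have exponent sum $\chi(g)$, and all but finitely many of them equal $t^{\chi(g)}$. Hence $\Lambda\le\bigoplus_\Omega E_0$. We put
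\[
M=\Lambda\cap\textstyle\bigoplus_\Omega T .
\]
For an element $f$ of a wreath product with sections in $E$, let $\Rf(f)$ be the set of points at which its section is odd.

\begin{lemma}\label{lm:elements}
Let $x\in X$.
\begin{enumerate}
\item[(i)] Some $\sigma_x\in P$ permutes the three lines over $x$ cyclically and preserves all other lines.
\item[(ii)] For every finite $Z\subset2\Z$ of even cardinality there is $f\in\Lambda$ with sections in $\langle e,u\rangle$ and $\Rf(f)=\{x\}\times\{0\}\times Z$.
\end{enumerate}
\end{lemma}

\begin{proof}
By (A3), any element of $\theta_\infty(N)$ can be placed at $x$, with the identity elsewhere. Placing $[e,a]$ gives (i).

For (ii) we compute under $\theta_\infty$. The element $t_0$ translates row $0$ and has no odd sections. Therefore $f_0=[e,t_0]$ has trivial permutation and $\Rf(f_0)=\{(0,0),(0,1)\}$. The element $t_0t_1^{-1}$ translates row $0$ by one step, and lies in $N$ by \eqref{eq:modN}. So $f_1=[f_0,t_0t_1^{-1}]$ lies in $N$, has trivial permutation, and satisfies $\Rf(f_1)=\{(0,0),(0,2)\}$. Products of conjugates of $f_1$ by even powers of $t_0$ give all the required sets. These products are words in $a,e,t$ with $\chi=0$, so their sections lie in $\langle e,u\rangle$.
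\end{proof}

Lamps of infinite order usually produce nontrivial cohomology, as they do in $\Z\wr\Z$. Here this is prevented by the fact that $t$ has a nontrivial section at every point.

\begin{lemma}\label{lm:drift}
If $\beta$ is a cocycle of $P$ and $\lambda\in\Lambda$, then $\|\beta(\lambda^k)\|=o(k)$.
\end{lemma}

\begin{proof}
Since $\lambda^2\in M$, we may assume that $\lambda\in M$. By the mean ergodic theorem, $\beta(\lambda^k)/k$ converges to the projection $D(\lambda)$ of $\beta(\lambda)$ onto the $\lambda$-invariant vectors. For $\lambda'\in M$, the vectors
\[
(\pi(\lambda')-1)\beta(\lambda^k)=(\pi(\lambda^k)-1)\beta(\lambda')
\]
are bounded in $k$, so $D(\lambda)$ is $M$-invariant. Thus $D$ is the projection of $\beta|_M$ onto the space $\Hh^M$ of $M$-invariant vectors. In particular, $D$ is a homomorphism, $\|D(\lambda)\|\le\|\beta(\lambda)\|$, and $D(g\lambda g^{-1})=\pi(g)D(\lambda)$ for $g\in P$. We must show that $D=0$.

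We may assume that $M$ is nontrivial. Identify it with a subgroup of $\bigoplus_\Omega\Z$, on which $P$ acts by signed permutations. An element $f\in\Lambda$ acts by changing the signs on $\Rf(f)$. By Lemma \ref{lm:elements}(ii) and transitivity, for any point $p$ and any finite set containing $p$ there is $f\in\Lambda$ such that $\Rf(f)$ meets that set exactly in $p$. It follows that $M$ contains a nonzero multiple of some basis vector $\delta_p$, and hence of every $\delta_p$. So $D$ extends to an equivariant linear map on $\bigoplus_\Omega\mathbb{Q}$. The vectors $D(\delta_p)$ have a common norm $\kappa$. They are pairwise orthogonal, because for $p\ne p'$ some $\pi(f)$ negates $D(\delta_p)$ and fixes $D(\delta_{p'})$.

Take $f$ as in Lemma \ref{lm:elements}(ii), and let $k$ be a multiple of the order of $t$ on $X$. Then $t^k$ fixes $\Rf(f)$ pointwise, so $[t^k,f]\in M$. At every point of $\Rf(f)$ this commutator has section $t^{-k}(t^e)^k=u^k$. By orthogonality,
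\[
k\kappa\sqrt{|Z|}\le\|D([t^k,f])\|\le2k\|\beta(t)\|+2\|\beta(f)\| .
\]
Letting $k\to\infty$ gives $\kappa\sqrt{|Z|}\le2\|\beta(t)\|$. Since $Z$ can be arbitrarily large, $\kappa=0$.
\end{proof}

\begin{proposition}\label{pr:limit}
Every harmonic cocycle $\beta$ of $P$ vanishes on $a$, $e$ and $V$, and satisfies
\[
\|\beta(u)\|^2\le\frac{2\,\mathcal{E}(\beta)}{|X|}.
\]
\end{proposition}

\begin{proof}
We first show that $\beta$ takes values in $\Hh^{P_1}$. Enumerate the lines as $\ell_1,\ldots,\ell_q$. For $0\le i\le q$, let $M_i$ consist of the elements of $M$ supported on $\ell_1,\ldots,\ell_i$. Let $M_{q+i}$ consist of the elements of $\Lambda$ whose sections on $\ell_{i+1},\ldots,\ell_q$ lie in $T$. This gives a chain
\[
1=M_0\le\cdots\le M_q=M\le\cdots\le M_{2q}=\Lambda\le M_{2q+1}:=P_1
\]
of normal subgroups of $P_1$.

For $i\le2q$, restriction to a single line $\ell$ embeds $M_i/M_{i-1}$ in $\bigoplus_\ell T$ or in $\bigoplus_\ell E_0/T$. Let $\phi(g)=\tau(g)(\ell)$. This is a homomorphism on $P_1/M_{i-1}$, and it is nontrivial because a power of a conjugate of $t$ translates $\ell$. Its kernel acts on $M_i/M_{i-1}$ by changing signs of coordinates, hence with finite orbits. So the pair $M_i/M_{i-1}\lhd P_1/M_{i-1}$ satisfies the hypotheses of Proposition \ref{pr:lamps}. The same is true for $i=2q+1$ and any line $\ell$, as $P_1/\Lambda$ is abelian.

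The orthogonal complement of $\Hh^{P_1}$ is the sum of the $P_1$-invariant spaces $\Hh_i=\Hh^{M_{i-1}}\ominus\Hh^{M_i}$. Let $\beta_i$ be the projection of $\beta|_{P_1}$ onto $\Hh_i$. Its restriction to $M_{i-1}$ is a homomorphism, which is zero by Lemma \ref{lm:drift}. So $\beta_i$ is a cocycle of $P_1/M_{i-1}$, and it is an almost coboundary by Proposition \ref{pr:lamps}. Thus the component of $\beta$ in $(\Hh^{P_1})^\perp$ is an almost coboundary on $P_1$, and hence on $P$. Being harmonic, it is zero.

Now $\beta|_{P_1}$ is a homomorphism, and it vanishes on $\Lambda$ by Lemma \ref{lm:drift}. So $\beta=J\tau$ on $P_1$, where $J$ is an equivariant linear map from the span of $\tau(P_1)$ to $\Hh^{P_1}$. Extend $J$ to $\R^{\mathcal{L}}$ by zero on the orthogonal complement. The cocycle $\beta-J\tau$ factors through the finite group $P/P_1$, so it is a coboundary. It is also harmonic, so $\beta=J\tau$ on $P$. In particular, $\beta$ vanishes on $a$, $e$ and $V$, and $\mathcal{E}(\beta)=2\|J\xi\|^2$.

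It remains to estimate $\beta(u)$. Write $\xi=\frac13\mathbf{1}+\sum_{x\in X}\xi_x$, where $\xi_x$ is supported on the three lines over $x$ and has sum zero. The operator $\pi(\sigma_x)$ fixes $J\mathbf{1}$ and $J\xi_{x'}$ for $x'\ne x$, while $1+\pi(\sigma_x)+\pi(\sigma_x)^2$ annihilates $J\xi_x$. So $J\mathbf{1}$ and the vectors $J\xi_x$ are mutually orthogonal. The $J\xi_x$ have equal norms, since $P$ is transitive on lines and permutes the triples. Hence
\[
\|J\xi_o\|^2\le\|J\xi\|^2/|X| .
\]
By (A1), $e$ changes the row of a line only over $o$, so $\rho(e)\xi-\xi=\rho(e)\xi_o-\xi_o$. Since $\beta(e)=0$, the cocycle identity gives
\begin{equation}\label{eq:u}
\beta(u)=\pi(t)^{-1}\big(\pi(e)\beta(t)-\beta(t)\big).
\end{equation}
Therefore $\|\beta(u)\|\le2\|J\xi_o\|$, and the bound follows.
\end{proof}

\begin{corollary}\label{cor:finite}
For all sufficiently large $m$, every harmonic cocycle $\beta$ of $(\Phi\theta_m)(F)$ satisfies
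\[
\|\beta(s)\|^2\le\frac{3\,\mathcal{E}(\beta)}{|X|}\qquad\text{for all }s\in\{a,e,u\}\cup V .
\]
\end{corollary}

\begin{proof}
Otherwise there are counterexamples $\beta_m$ of energy $1$ for arbitrarily large $m$, and we may assume that they all fail at the same $s$. View them as cocycles of $F$. As $\|\beta_m(g)\|\le|g|$, along a subsequence the functions $\|\beta_m(g)\|^2$ converge pointwise. The limit is conditionally negative definite. So it equals $\|\beta(g)\|^2$ for a cocycle $\beta$ of $F$ whose values span a dense subspace \cite[Appendix C]{bhv}.

The identity $2\langle\beta(g),\beta(h)\rangle=\|\beta(g)\|^2+\|\beta(h)\|^2-\|\beta(g^{-1}h)\|^2$ shows that inner products converge as well. Hence $\beta$ is harmonic, has energy $1$, and satisfies $\|\beta(s)\|^2\ge3/|X|$. By Lemma \ref{lm:approx}, $\beta$ vanishes on the kernel of $F\to P$. This kernel is normal, so it also fixes every value of $\beta$. Thus $\beta$ is a cocycle of $P$, which contradicts Proposition \ref{pr:limit}.
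\end{proof}

We are now ready to choose the two sequences.

\begin{proof}[Proof of Theorem \ref{th:main}]
Suppose that $n_i$ and $m_i$ have been chosen for $i<j$. Apply Proposition \ref{pr:growth} to the composite of the recursions chosen so far, which is the identity if $j=1$. It lets us choose $r_j\ge j$ and then $n_j$ such that the ball of radius $r_j$ in $\Phi_j(F)$ has at most $\exp(r_j^{\alpha+1/j})$ elements. Next choose $m_j\ge j|X_j|$ so large that Corollary \ref{cor:finite} holds for $\Phi=\Phi_j$ and $m=m_j$. Let $G$ be the resulting group.

By \eqref{eq:quotient}, the balls of $G$ satisfy $|B(r_j)|\le\exp(r_j^{\alpha+1/j})$. This gives the bound on the $\liminf$. As $|B(r)|$ is submultiplicative and $\alpha<1$, the growth is subexponential. By Lemma \ref{lm:not-nilpotent} and Gromov's theorem it is superpolynomial.

On the level below $X_j$, each element of $G$ permutes the cycles and rotates them. The sum of the rotations is a homomorphism $G\to\Z/2m_j\Z$, which sends the image of a word $w$ to $|X_j|\chi(w)$. Since $m_j/|X_j|\to\infty$, every word which is trivial in $G$ has $\chi(w)=0$. So $\chi$ descends to a surjection $G\to\Z$.

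Finally, let $\beta$ be a harmonic cocycle of $G$. By \eqref{eq:quotient} it is a harmonic cocycle of $(\Phi_j\theta_{m_j})(F)$ for every $j$. Since $|X_j|\to\infty$, Corollary \ref{cor:finite} shows that $\beta$ vanishes on $a$, $e$, $u$ and $V$. We check that $\beta(t)$ is invariant. It is fixed by $\pi(e)$, by \eqref{eq:u}. If $s\in\{a\}\cup V$, then $s$ commutes with $t$, so $\pi(s)\beta(t)=\beta(st)=\beta(ts)=\beta(t)$. Harmonicity reduces to $\beta(t)+\beta(t^{-1})=0$, which says that $\pi(t)$ fixes $\beta(t)$. Hence $\beta(t)$ is $G$-invariant and $\beta(g)=\chi(g)\beta(t)$ for all $g$. Every reduced class has a harmonic representative, so the theorem follows.
\end{proof}

\begin{remark}
The lengths $m_j$ come from a compactness argument, so we have no explicit bound on the growth between the radii $r_j$. We do not know whether a group of intermediate growth with property $H_{FD}$ can satisfy $|B(r)|\le\exp(Cr^{\eta})$ for some $\eta<1$ and all $r$.
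\end{remark}

\end{document}
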